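\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[numbers,sort&compress]{natbib}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\z}{\zeta}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Kh}{\widehat K}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\bra}[1]{\left(#1\right)}

\title{\bf Linear independence of hypergeometric series with harmonic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Insert into a hypergeometric series all products of harmonic numbers of total order at most $k$, with polynomial coefficients. The resulting sums span a rational vector space of dimension at most $\exp(C\sqrt k)$. We prove unconditionally that this dimension is at least $\exp(c\sqrt k)$ for large $k$, with an explicit $c>0$. The result holds for every geometrically convergent hypergeometric series with positive rational parameters and rational argument, such as Ap\'ery's series for $\z(3)$ and Zhao's series for $\z(5)$. It also holds for the classical nonlinear Euler sums. It follows that no finite collection of parametric identities evaluates all these sums, and that Euler sums cannot be reduced to multiple zeta values of bounded depth and no larger weight.
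\end{abstract}
\noindent\textbf{Keywords:} linear independence, harmonic numbers, Zhao's series, Ap\'ery-like series, Euler sums, zero estimates

\section{Introduction}
Ap\'ery's series for $\z(3)$ \cite{apery} has relatives of higher weight, once the harmonic numbers $H_n^{(r)}=\sum_{m=1}^n m^{-r}$ are allowed in the summand. The first of them is Koecher's formula \cite{koecher}
\[
\z(5)=\sum_{n\ge1}\frac{(-1)^{n-1}}{n^3\binom{2n}{n}}\bra{\frac{2}{n^2}-\frac52H_{n-1}^{(2)}}.
\]
The same happens for Zhao's series, proved by Au \cite{auseeds},
\begin{equation}\label{eq:zhao}
\sum_{n\ge1}\frac{a_n}{n^9}\bra{5532n^4-5600n^3+2275n^2-425n+30}=-380928\,\z(5),
\end{equation}
in which
\[
a_n=\bra{-\frac{1024}{3125}}^n\frac{(1)_n^9}{(\frac12)_n^5(\frac15)_n(\frac25)_n(\frac35)_n(\frac45)_n}
\]
and $(x)_n$ is the Pochhammer symbol. Shalev \cite{shalev} placed \eqref{eq:zhao} in a four-parameter identity. Its Taylor coefficients express $\z(7)$, $\z(9)$ and products of zeta values through the terms $a_n$ and harmonic numbers. Many other evaluations of this kind have been proved or conjectured \cite{borweinbradley,auharmonic,sun}.

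Each evaluation is a linear relation, and so bounds a dimension from above. It is natural to ask how much is left when all relations have been used, that is, how many of these sums are linearly independent. The published lower bounds known to us grow at most linearly with the weight $k$. Linear growth comes from the transcendence of a single number such as $\pi$. For the odd zeta values up to $\z(k)$, Ball and Rivoal \cite{ballrivoal} obtained the order $\log k$, and Fischler \cite{fischler} the order $\sqrt{k/\log k}$. For a general series, the closest result is that of Fischler and Rivoal \cite{fischlerrivoal}, who obtained the order $\log k$ by dividing the terms of a $G$-function by powers $(n+j)^s$ with $s\le k$.

Here we determine the order of magnitude of the logarithm of the dimension. For the terms $a_n$, and for any nonempty finite set $J$ of positive integers, let $V_k$ be the $\Q$-span of the sums
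\begin{equation}\label{eq:twists}
\sum_{n\ge0}a_n\,n^l\,H_{j_1n}^{(r_1)}\cdots H_{j_mn}^{(r_m)},
\qquad l,m\ge0,\quad j_i\in J,\quad r_1+\dots+r_m\le k.
\end{equation}
We prove (Corollary~\ref{cor:all}) that
\begin{equation}\label{eq:growth}
\bra{\frac{\pi}{3}+o(1)}\sqrt{|J|k}\;\le\;\log\dim_\Q V_k\;\le\;\bra{\pi\sqrt{\frac23}+o(1)}\sqrt{|J|k}.
\end{equation}
The same bounds hold for a general hypergeometric term (Theorem~\ref{thm:main}), and with $|J|=1$ for Ap\'ery-like series and for Euler sums (Section~\ref{sec:classical}). They rule out several kinds of closed form. For example, if $J=\{1,2,5,10\}$ and $k$ is large, then at least $e^{2\sqrt k}$ of the sums \eqref{eq:twists} are linearly independent modulo all polynomials in zeta values of weight at most $5k/4$ (Corollary~\ref{cor:closed}). We do not close the gap between the two constants in \eqref{eq:growth}. Nor do we prove the irrationality of any particular sum, or a new bound for the odd zeta values alone.

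The proof works with a large matrix of moments, as in the determinant method of Zudilin \cite{zudilin} and in Fauzan's proof of the irrationality of $\z(5)$ \cite{fauzan}. The saving in its denominators is of the kind used by Fischler \cite{fischler}. The main step is a description of the kernel of the matrix. It starts from a difference equation for the generating series of the moments, an idea that appears for scalar Hankel matrices in \cite{flsz,davidson}, and follows the pattern of Shidlovskii's lemma \cite{shidlovskii}.

\section{A lower bound for the dimension}\label{sec:main}

Fix a finite set $J$ of positive integers and a nonempty set $I\subset J\times\Z_{\ge1}$. To each $(j,r)\in I$ attach a variable $y_{j,r}$ of weight $r$. Let $Y_k$ be the space of polynomials over $\Q$ in these variables of weight at most $k$, and put
\[
M(k)=\dim Y_k,\qquad R_k=\Q[x]\otimes Y_k,\qquad K=\Q(x).
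\]
An element $f\in K\otimes Y_k$ becomes a meromorphic function $f(x)$ under the substitution
\[
y_{j,r}=H_{jx}^{(r)},\qquad H_x^{(r)}=\sum_{m\ge1}\bra{\frac1{m^r}-\frac1{(m+x)^r}}.
\]
The shift $x\mapsto x+1$ then corresponds to the automorphism $\sigma$ given by
\begin{equation}\label{eq:shift}
\sigma x=x+1,\qquad \sigma y_{j,r}=y_{j,r}+t_{j,r},\qquad t_{j,r}=\sum_{i=1}^j\frac1{(jx+i)^r}.
\end{equation}

Let $\mu\ge0$, let $\alpha_1,\dots,\alpha_\mu,\beta_1,\dots,\beta_\mu$ be positive rationals, and let $z<1$ be a nonzero rational. Put
\begin{equation}\label{eq:u}
u_n=z^n\prod_{i=1}^\mu\frac{(\alpha_i)_n}{(\beta_i)_n},\qquad
\rho(x)=z\prod_{i=1}^\mu\frac{x+\alpha_i}{x+\beta_i},\qquad
S(f)=\sum_{n\ge0}u_nf(n).
\end{equation}
Fix $\eta>0$ smaller than all the $\alpha_i$, $\beta_i$ and $1/j$ with $j\in J$. We apply $S$ only to those $f$ whose coefficients have no pole in $\operatorname{Re}x\ge-\eta$. For $-1<z<0$, the residue theorem gives
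\begin{equation}\label{eq:barnes}
S(f)=-\frac1{2\pi i}\int_{-\eta-i\infty}^{-\eta+i\infty}w(x)f(x)\,dx,\qquad
w(x)=\frac{\pi(-z)^x}{\sin\pi x}\prod_{i=1}^\mu\frac{\Gamma(x+\alpha_i)\Gamma(\beta_i)}{\Gamma(\alpha_i)\Gamma(x+\beta_i)}.
\end{equation}
The integral is analytic in $z$ off $[0,\infty)$, and we use it to define $S(f)$ for $z\le-1$. We call all this the \emph{hypergeometric case}. We also allow the \emph{Euler case}, in which $J=\{1\}$, $I=J\times\Z_{\ge1}$, $\rho=1$, and $S$ is the integral in \eqref{eq:barnes} with $w(x)=\pi^2/\sin^2\pi x$. Shifting the sum or the contour by one, we get
\begin{equation}\label{eq:tel}
S(f)-S(\rho\,\sigma f)=\begin{cases}f(0)&\text{in the hypergeometric case},\\ f'(0)&\text{in the Euler case}.\end{cases}
\end{equation}
In both cases, let $V_k=S(R_k)\subset\R$.

\begin{theorem}\label{thm:main}
Let $a,b\ge0$ be integers and $k=2a+b+1$. Put $\tau=\log(k+2)$ in the hypergeometric case and $\tau=k+2$ in the Euler case. Then
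\begin{equation}\label{eq:main}
c\,\min\left\{\frac{M(a)}{\tau},\ \sqrt{\frac{M(b)}{\tau}}\right\}\le\dim_\Q V_k\le c^{-1}k\,M(k),
\end{equation}
where $c>0$ depends only on $J$ and on the parameters in \eqref{eq:u}.
\end{theorem}

The lower bound is proved in Section~\ref{sec:proof}. The upper bound is a reduction by telescoping, which we record for later use. Write $f=f_++f_-$, where $f_+$ has polynomial coefficients and the coefficients of $f_-$ vanish at infinity. For $g\in R_k$ put $Tg=(\rho\,\sigma g)_+$. By \eqref{eq:tel},
\begin{equation}\label{eq:reduction}
S(g-Tg)=g(0)+S\bigl((\rho\,\sigma g)_-\bigr),
\end{equation}
with $g'(0)$ in place of $g(0)$ in the Euler case.

In the hypergeometric case, $T-z$ lowers the degree in $x$, so $1-T$ is invertible on $R_k$. In the Euler case, let $h$ be a monomial in $Y_k$ and $P\in\Q[x]$, and choose $\widetilde P$ with $\sigma\widetilde P-\widetilde P=P$ and $\widetilde P(0)=0$. Then $(T-1)(\widetilde Ph)$ is $Ph$ plus terms of lower weight. Hence $1-T$ maps $xR_k$ onto $R_k$, and $g'(0)$ is rational for $g\in xR_k$. Thus in both cases
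\begin{equation}\label{eq:span}
V_k\subset\Q+\bigl\{S\bigl((\rho\,\sigma g)_-\bigr):g\in R_k\bigr\}.
\end{equation}
The coefficients of $\rho\,\sigma g$ have poles of order $O(k)$ in a fixed finite set, which gives the upper bound in \eqref{eq:main}.

\begin{corollary}\label{cor:all}
If $I=J\times\Z_{\ge1}$, then \eqref{eq:growth} holds as $k\to\infty$.
\end{corollary}

\begin{proof}
The monomials of weight $k$ are the partitions of $k$ with parts of $|J|$ colours. The estimate of Hardy and Ramanujan \cite{hardyramanujan} therefore gives
\[
\log M(k)\sim\pi\sqrt{2|J|k/3}.
\]
Take $a=\lfloor k/6\rfloor$ and $b=k-2a-1$ in \eqref{eq:main}. Both $\log M(a)$ and $\frac12\log M(b)$ are then asymptotic to $\frac\pi3\sqrt{|J|k}$.
\end{proof}

\begin{corollary}\label{cor:finite}
In the hypergeometric case, if $I$ is finite, then $\dim_\Q V_k\gg\sqrt{k^{|I|}/\log k}$.
\end{corollary}

\begin{proof}
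Here $M(k)\asymp k^{|I|}$, and we take $a=\lfloor(k-1)/3\rfloor$.
\end{proof}

So the powers of a single harmonic number already give a space of infinite dimension.

\section{Ap\'ery-like series and Euler sums}\label{sec:classical}

Two families of sums with harmonic numbers have been studied at length by experiment. Borwein and Bradley \cite{borweinbradley} looked for integer relations between zeta values and the sums obtained by inserting harmonic numbers into Ap\'ery's series, and found their generating function for $\z(4n+3)$ in this way. Bailey, Borwein and Girgensohn \cite{bbg} did the same for Euler sums. Flajolet and Salvy \cite{flajoletsalvy} proved many reductions of Euler sums by contour integration. In both families, most sums of large weight appear to have no reduction, which a numerical search cannot confirm.

Let $E_k$ be the $\Q$-span of $1$ and the sums
\begin{equation}\label{eq:classical}
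\sum_{n\ge1}\frac{c_n}{n^s}\,H_{n-1}^{(r_1)}\cdots H_{n-1}^{(r_m)},\qquad m\ge0,\quad s+r_1+\dots+r_m\le k,
\end{equation}
for one of the following three choices:
\[
c_n=(-1)^n\binom{2n}{n}^{-1},\ s\ge1;\qquad c_n=(-1)^n,\ s\ge1;\qquad c_n=1,\ s\ge2.
\]
They give the Ap\'ery-like series, the alternating Euler sums and the Euler sums.

\begin{corollary}\label{cor:classical}
For each of the three choices, as $k\to\infty$,
\[
\bra{\frac\pi3+o(1)}\sqrt k\le\log\dim_\Q E_k\le\bra{\pi\sqrt{\frac23}+o(1)}\sqrt k.
\]
\end{corollary}

\begin{proof}
Take $I=\{1\}\times\Z_{\ge1}$ and write $y_r=y_{1,r}$. There are at most $kM(k)$ sums \eqref{eq:classical}, which gives the upper bound. For the lower bound we compare $V_k$ with $E_{k+1}$ and use Corollary~\ref{cor:all}. Below, $h$ is a monomial in $Y_k$, and $s\ge1$ is at most $k$ minus the weight of $h$.

For $u_n=(-1)^n$, \eqref{eq:span} shows that $V_k$ lies in the span of $1$ and the numbers $S(h/(x+1)^s)$. By Abel's theorem these are sums \eqref{eq:classical}, so $V_k\subset E_k$.

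For $u_n=(-1)^n\binom{2n}{n}^{-1}=(-\frac14)^n(1)_n/(\frac12)_n$, we also need the numbers $S(h/(2x+1))$. Since
\[
\frac{u_{n-1}}{2n-1}=-\frac{2u_n}{n},\qquad \frac{u_{n-1}}{n^s}=u_n\bra{\frac{2}{n^{s+1}}-\frac4{n^s}},
\]
we get $V_k\subset E_{k+1}$.

For $c_n=1$ we use the Euler case. If $s\ge2$ and $f=h/(x+1)^s$, then moving the contour to the right gives $S(f)=\sum_{n\ge0}f'(n)$. The derivative of $H_x^{(r)}$ is $r(\z(r+1)-H_x^{(r+1)})$, so $S(f)$ lies in
\[
E'=E_{k+1}+\z(2)E_{k+1}+\dots+\z(k+1)E_{k+1}.
\]
For $s=1$, apply \eqref{eq:tel} to $g=y_1h$. Here $g'(0)\in\Q\,\z(2)$, and $\sigma g-g$ is a nonzero multiple of $h/(x+1)$ plus terms with $s\ge2$. So $S(h/(x+1))\in E'$ too. Hence $V_k\subset E'$, and $\dim V_k\le(k+1)\dim E_{k+1}$.
\end{proof}

A supply of closed forms that is smaller than these dimensions cannot contain all the sums. We give three instances.

\begin{corollary}\label{cor:closed}
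The following hold for all sufficiently large $k$.
\begin{enumerate}
\item[(i)] Let $I=J\times\Z_{\ge1}$. Fix $A>0$ and finitely many complex power series, each in finitely many variables. Then $V_k$ is not contained in the $\Q$-span of their coefficients of degree at most $k^A$.
\item[(ii)] For $J=\{1,2,5,10\}$, at least $e^{2\sqrt k}$ of the sums \eqref{eq:twists} are linearly independent modulo the $\Q$-span of the products $\z(s_1)\cdots\z(s_m)$ with $m\ge0$, integers $s_i\ge2$, and $\sum s_i\le5k/4$.
\item[(iii)] Some Euler sum of weight at most $k$ is not a rational combination of multiple zeta values of weight at most $k$ and depth at most $\sqrt k/\log k$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (i) there are only $k^{O(1)}$ coefficients. In (ii) the products are rational multiples of monomials in $\z(2),\z(3),\z(5),\z(7),\dots$. By the count of partitions into odd parts \cite{hardyramanujan}, their span has dimension at most $\exp((\pi\sqrt{5/12}+o(1))\sqrt k)$. Both $\pi\sqrt{5/12}$ and $2$ are smaller than the constant $2\pi/3$ given by \eqref{eq:growth}. In (iii) there are at most $(k+1)^{\sqrt k/\log k}=e^{(1+o(1))\sqrt k}$ multiple zeta values, and $\pi/3>1$.
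\end{proof}

Part (i) applies to the right-hand sides of any finite set of parametric identities, such as those of \cite{shalev,auharmonic}. Applied to the series $\prod_i(1-\xi_it_i)^{-1}$, it also excludes evaluations by polynomials of degree at most $k^A$ in finitely many constants $\xi_i$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Fix $a$, $b$ and $k=2a+b+1$, and let $d=\dim_\Q V_k$. We build an integer matrix from the coordinates of the numbers $S(fg)$ in a basis of $V_k$. Lemma~\ref{lem:height} bounds its entries. Lemma~\ref{lem:small} gives many real vectors on which it is very small, and Lemma~\ref{lem:kernel} keeps these vectors away from its kernel.

The letters $C,C_0,C_1,\dots$ denote positive constants that depend only on $J$ and the parameters in \eqref{eq:u}, and $C$ need not be the same at each occurrence. Constants implied by $O$ and $\ll$ may also depend on $I$, $a$ and $b$. We call $\binom xl h$, with $h$ a monomial in the $y_{j,r}$, a \emph{basic element} of degree $l$.

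\begin{lemma}\label{lem:height}
Fix a basis of $V_k$. For every $\ell\ge1$ there is a positive integer $D_\ell\ll e^{C\tau\ell}$ such that, for every basic $f\in R_k$ of degree at most $\ell$, the coordinates of $D_\ell S(f)$ are integers of size $\ll e^{C\tau\ell}$.
\end{lemma}

\begin{proof}
It is enough to express $S(f)$, with these bounds, through any finite list of real numbers that does not depend on $\ell$. A fixed $\Q$-linear projection onto $V_k$ then gives the claim.

Consider the hypergeometric case, and let $f=\binom xlh$. Then $f=g-Tg$ with
\[
g=\sum_{m=0}^{l}(1-z)^{-m-1}(T-z)^mf.
\]
The right side of \eqref{eq:reduction} is a fixed linear form in the Taylor coefficients of order at most $\mu+k$ of the polynomial coefficients of $g$. They are taken at the points of the finite set $X_0$ formed by $0$, the $1-\beta_i$, and the $1-i/j$ with $1\le i\le j$, $j\in J$. So it suffices to bound the sizes and a common denominator of these Taylor coefficients for $z^{-n}T^nf$, where $n\le\ell$.

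The map $\rho\sigma$ preserves vanishing at infinity, so $T^nf=((\rho\sigma)^nf)_+$. Hence each coefficient of $z^{-n}T^nf$ is a bounded integer multiple of a polynomial $F_+$, where
\[
F=\binom{x+n}{l}\prod_{i=1}^\mu\frac{(x+\alpha_i)_n}{(x+\beta_i)_n}\ \prod_{\nu}\ \sum_{i=1}^{j_\nu n}\frac1{(j_\nu x+i)^{r_\nu}},\qquad\sum_\nu r_\nu\le k.
\]
Let $D$ be a common denominator of the $\alpha_i$, $\beta_i$ and $1/j$. Let $X$ consist of $X_0$ and the zeros of all the linear factors above. Then $X\subset D^{-1}\Z\cap[-C_0\ell,C_0\ell]$ for some $C_0\ge1$. On the circle $|x|=2C_0\ell$ we have $|F|\le e^{3C_0\ell}3^{\mu\ell}$. By Cauchy's formula, the Taylor coefficients of $F_+$ on $X_0$ are $\ll e^{C\ell}$.

For a prime $p$, let $|\cdot|_{\xi,\varrho}$ be the multiplicative norm on $K$ given by
\[
\Bigl|\sum c_i(x-\xi)^i\Bigr|_{\xi,\varrho}=\max|c_i|_p\,\varrho^i.
\]
We bound the denominators in two ways. First take $\xi=0$ and $\varrho=|D|_p^{-1}\ge1$. The corresponding disc contains $X$, and $F_+$ is a part of the expansion of $F$ at infinity. So $|F_+|_{0,\varrho}\le|F|_{0,\varrho}\le\varrho^{\,l}/|l!|_p$. This shows that $D^\ell\ell!$ is a common denominator.

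Next let $p\nmid D$, let $p^e$ be the largest power of $p$ not exceeding $2DC_0\ell$, and take $\xi\in X$ and $\varrho=p^{-e}$. Distinct points of $X$ are at $p$-adic distance at least $\varrho$. Among $n\le\ell$ consecutive $p$-adic integers, the number divisible by $p^i$ is $\lfloor n/p^i\rfloor$ or one more. Summing over $i\le e$, we get
\[
p^{-e}|n!|_p\le|(x+\gamma)_n|_{\xi,\varrho}\le|n!|_p\qquad(\gamma\in D^{-1}\Z).
\]
Therefore $|F|_{\xi,\varrho}\le p^{e(\mu+k)}$ for all $\xi\in X$. The principal part of $F$ at $\xi$ obeys the same bound, first for the norm centred at $\xi$, and hence for the norms centred at the other points of $X$. Subtracting all principal parts, we find $|F_+|_{\xi,\varrho}\le p^{e(\mu+k)}$. So the Taylor coefficients that we need have $p$-adic size at most $p^{e\kappa}$, where $\kappa=2(\mu+k)$.

Use the second bound for the primes $p\le\ell/\kappa$ not dividing $D$, and the first for all other primes. By the prime number theorem, the logarithm of the common denominator is at most
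\[
C\ell+\sum_{p\le\ell/\kappa}\kappa\log(2DC_0\ell)+\sum_{\ell/\kappa<p\le\ell}\frac{\ell\log p}{p-1}\le(C+\log\kappa+o(1))\,\ell.
\]
This settles the hypergeometric case.

In the Euler case, apply \eqref{eq:tel} to $\widetilde Ph$, with $\widetilde P$ as in Section~\ref{sec:main}. It gives
\[
S(Ph)=-\widetilde P'(0)h(0)-S\bigl(\widetilde P(x+1)(\sigma h-h)\bigr).
\]
Here $\sigma h-h$ is an integer combination of terms $h_1/(x+1)^s$, where $s\ge1$ and the weight of the monomial $h_1$ is smaller by $s$ than that of $h$. With $\delta P=(P-P(0))/x$ we have
\[
\frac{\widetilde P(x+1)}{(x+1)^s}=(\delta^s\widetilde P)(x+1)+\sum_{i=0}^{s-1}\frac{(\delta^i\widetilde P)(0)}{(x+1)^{s-i}}.
\]
By induction on the weight, this expresses $S(Ph)$ through $1$ and finitely many numbers $S(h_1/(x+1)^s)$. Each coefficient involves at most $k+1$ applications of $\delta$, to polynomials of degree at most $\ell+1$.

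In the basis $\binom xm$, the maps $P\mapsto\widetilde P$ and $\sigma$ have integer matrices, and
\[
\delta\binom xm=\frac1m\sum_{i=0}^{m-1}(-1)^{m-1-i}\binom xi\qquad(m\ge1).
\]
None of the three maps more than doubles the sum of the absolute values of the coordinates. So for $P=\binom xl$ the coefficients are $O(1)$, with common denominator $\operatorname{lcm}(1,\dots,\ell+1)^{k+1}\ll e^{(k+2)\ell}$.
\end{proof}

Let $F_N$ be the real Euclidean space whose orthonormal basis consists of the basic elements of $R_a$ of degree less than $N$. It has dimension $NM(a)$. We extend $S$ by $\R$-linearity.

\begin{lemma}\label{lem:small}
For all positive integers $N$, $L$ and $Q$, there is a subspace $\calT\subset F_N$ of codimension at most $C_1Q$ such that
\[
|S(fg)|\ll e^{C(N+L)-Q}\,\|f\|
\]
for all $f\in\calT$ and all basic $g\in R_{k-a}$ of degree less than $L$.
\end{lemma}

\begin{proof}
Comparison with the series for $(1-t)^{-|x|}$ gives $|\binom xl|\le t^{-l}(1-t)^{-|x|}$ for $0<t<1$. The functions $H_{jx}^{(r)}$ are holomorphic and $O(\log(2+|x|))$ in $\operatorname{Re}x\ge-\eta$. So for a fixed $\varepsilon>0$, chosen in terms of $z$ only, we have in this half-plane
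\begin{equation}\label{eq:fg}
|f(x)|\ll e^{CN+\varepsilon|x|}\|f\|,\qquad|g(x)|\ll e^{CL+\varepsilon|x|}.
\end{equation}
If $0<z<1$, choose $\varepsilon$ with $ze^{3\varepsilon}<1$, and define $\calT$ by $f(n)=0$ for $0\le n<C_1Q$, with $C_1$ a large integer. The remaining terms of the series satisfy the required bound.

Otherwise $S$ is given by the integral in \eqref{eq:barnes}, and we take $\varepsilon=\frac12$. Require $f$ to have double zeros at $0,1,\dots,Q$, and move the contour to $\operatorname{Re}x=Q+\frac12$. On this line Stirling's formula gives $|w(x)|\ll e^{CQ-3|\operatorname{Im}x|}$. By \eqref{eq:fg}, the part $|\operatorname{Im}x|\ge C_2Q$ of the integral satisfies the required bound if $C_2$ is large.

Cover the remaining segment by at most $4C_2+1$ discs of radius $Q/4$ centred on it. The concentric discs of radius $Q$ lie in $\operatorname{Re}x>0$, and $|f|\ll e^{CN+CQ}\|f\|$ on them. Require $f$ also to vanish to order $C_3Q$ at each centre, with $C_3$ an integer. The Schwarz lemma then gains a factor $4^{-C_3Q}$ on the segment, which is enough if $C_3$ is large. In all we have imposed at most $C_1Q$ real linear conditions.
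\end{proof}

By \eqref{eq:shift} and Taylor's formula, $\sigma$ acts on $K\otimes Y_k$ by
\begin{equation}\label{eq:action}
\sigma(q\otimes\omega)=q(x+1)\exp\Bigl(\sum t_{j,r}\partial_{j,r}\Bigr)\omega,\qquad\partial_{j,r}=\frac{\partial}{\partial y_{j,r}}.
\end{equation}
The next lemma is a form of the well-known algebraic independence of the harmonic sequences (compare \cite{karr}).

\begin{lemma}\label{lem:stable}
Let $\Lambda$ be a finite-dimensional $\Q$-space with commuting nilpotent operators $\partial_{j,r}$, almost all zero, and let $\sigma$ act on $K\otimes\Lambda$ by the first formula in \eqref{eq:action}. Then every $\sigma$-stable $K$-subspace has the form $K\otimes U$, where $U\subset\Lambda$ is stable under all the $\partial_{j,r}$.
\end{lemma}

\begin{proof}
We first show that a vector $\omega$ fixed by $\sigma$ lies in $\Lambda$ and is killed by all the $\partial_{j,r}$. Use induction on the least $m$ such that all products of $m$ of these operators kill $\omega$. The operators commute with $\sigma$, so the claim holds for the vectors $c_{j,r}=\partial_{j,r}\omega$. Then $\sigma\omega=\omega$ reads
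\[
\omega(x)-\omega(x+1)=\sum t_{j,r}c_{j,r}.
\]
On the left, the coefficients of $(x-\xi)^{-r}$ add up to zero as $\xi$ runs through a class modulo $\Z$. If $j$ is the largest index with $c_{j,r}\ne0$ for a given $r$, this fails on the right for the class of $-1/j$. So all the $c_{j,r}$ vanish, and $\omega$ is constant.

Now take a stable subspace of dimension $s$. Its top exterior power is a line $K\omega$ in $K\otimes\bigwedge^s\Lambda$, where the $\partial_{j,r}$ act as derivations, and $\sigma\omega=\chi\omega$ for some $\chi\in K$. Some product of the operators takes $\omega$ to a nonzero vector killed by all of them. Any nonzero coordinate $q$ of that vector satisfies $\sigma q=\chi q$, so $\omega/q$ is fixed by $\sigma$. By the first part, $\omega/q$ is constant and is killed by the $\partial_{j,r}$. The subspace is $\{v:v\wedge\omega=0\}$, so it has the stated form.
\end{proof}

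Let $W=\operatorname{Hom}_\Q(V_k,\Q)$ and $\Kh=\Q((1/x))$. The degree of an element of $\Kh$ is the largest exponent of $x$ in it. For $\lambda\in W$ and $f\in R_k$, define
\[
Z(\lambda\otimes f)=\sum_{l\ge0}\lambda\bigl(S(x^lf)\bigr)\,x^{-l-1}\in\Kh.
\]
Since $Z(\lambda\otimes xf)=xZ(\lambda\otimes f)-\lambda(S(f))$, the map $Z$ is $\Q[x]$-linear modulo polynomials. Let $\widehat Z\colon K\otimes W\otimes Y_k\to\Kh$ be the $K$-linear map that agrees with $Z$ on $W\otimes Y_k$. On $W\otimes R_k$ it agrees with $Z$ modulo $\Q[x]$.

If $f$ is divisible by a suitable fixed polynomial, then $\rho\,\sigma f\in R_k$ and $f$ has a double zero at $0$. In that case \eqref{eq:tel} gives $S(x^lf)=S((x+1)^l\rho\,\sigma f)$ for all $l$, which says that $\sigma Z(\lambda\otimes f)=Z(\lambda\otimes\rho\,\sigma f)$. By $K$-linearity,
\begin{equation}\label{eq:Zshift}
\sigma\widehat Z(\ff)\equiv\widehat Z(\rho\,\sigma\ff)\pmod K\qquad\text{for all }\ff\in K\otimes W\otimes Y_k.
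\end{equation}

Put
\[
W_0=\{\lambda\in W:Z(\lambda\otimes1)\in K\}.
\]
We claim that $W_0\ne W$. Otherwise let $q\ne0$ be a common denominator of all the $Z(\lambda\otimes1)$. Each $Z(\lambda\otimes q)$ is then a polynomial, hence zero, so $S(x^lq)=0$ for all $l$. In the hypergeometric case, regard $\sum u_nq(n)$ as an analytic function of $z$. All its derivatives vanish at the given point, although it is not identically zero. In the Euler case, the series $B(x)=\sum S(x^l)x^{-l-1}$ is rational, while \eqref{eq:tel} gives $B(x)-B(x-1)=x^{-2}$. This equation has no rational solution, as in the proof of Lemma~\ref{lem:stable}. The claim follows.

For $\ff=\sum\lambda_i\otimes f_i\in W\otimes R_a$ and $g\in R_{k-a}$, write $\langle\ff,g\rangle=\sum\lambda_i(S(f_ig))$.

\begin{lemma}\label{lem:kernel}
Let $A$ be an integer with $A>dM(a)/M(b)$, let $N$ be sufficiently large, and put $L=AN$. Suppose that $\ff\in W\otimes R_a$ has degree less than $N$ in $x$, and that $\langle\ff,g\rangle=0$ for all $g\in R_{k-a}$ of degree less than $L$. Then $\ff\in W_0\otimes R_a$.
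\end{lemma}

\begin{proof}
Let $\calN$ be the $K$-space of pairs $(\uu,r)$, where $\uu\in K\otimes W\otimes Y_a$ and $r\colon K\otimes Y_{k-a}\to\Kh$ is a $K$-linear map with
\[
r(g)\equiv\widehat Z(\uu g)\pmod K\qquad\text{for all }g.
\]
As coordinates on $\calN$ we take the coefficients of $\uu$ in a fixed basis of $W\otimes Y_a$, and the rational functions $r(h)-\widehat Z(\uu h)$ for the monomials $h\in Y_{k-a}$. By \eqref{eq:Zshift},
\[
\Phi(\uu,r)=(\rho\,\sigma\uu,\ \sigma\circ r\circ\sigma^{-1})
\]
is a $\sigma$-semilinear bijection of $\calN$. Neither $\calN$ nor $\Phi$ depends on $N$ or $\ff$.

Define $r_0$ by $r_0(h)=Z(\ff h)$ on monomials. Then $v_0=(\ff,r_0)$ lies in $\calN$ and has polynomial coordinates. The hypothesis says that $\deg r_0(h)<-L$. Put $v_i=\Phi^iv_0=(\ff_i,r_i)$. Since $\deg\rho=0$ and $\deg t_{j,r}<0$, we still have
\begin{equation}\label{eq:degrees}
\deg\ff_i<N,\qquad\deg r_i(h)<-L.
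\end{equation}
For $i<\dim\calN$, the coordinates of the $v_i$ have a common denominator independent of $N$ and $\ff$.

Let $\calS$ be the $K$-span of all the $v_i$. Then $\Phi\calS=\calS$, and $v_0,\dots,v_{s-1}$ is a basis of $\calS$, where $s=\dim\calS$. Let $\calU$ be the image and $\calS_0$ the kernel of the projection $(\uu,r)\mapsto\uu$ on $\calS$, and let $s_1$ and $s_0$ be their dimensions. The elements of $\calS_0$ are $K$-valued linear forms on $K\otimes Y_{k-a}$.

We first bound $s_0$. Choose $s_1$ coefficients of $\uu$ that are coordinates on $\calU$, and $s_0$ monomials $h$ such that the values $r(h)$ are coordinates on $\calS_0$. These coefficients and the corresponding functions $r(h)-\widehat Z(\uu h)$ together are coordinates on $\calS$. So their determinant $\Delta$ at $v_0,\dots,v_{s-1}$ is a nonzero rational function. Its denominator has bounded degree, so $\deg\Delta\ge-O(1)$.

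On $\calU$, each map $\uu\mapsto\widehat Z(\uu h)$ is a $\Kh$-linear combination of the $s_1$ chosen coefficients. Column operations over $\Kh$ therefore replace $r(h)-\widehat Z(\uu h)$ by $r(h)$ without changing $\Delta$. By \eqref{eq:degrees}, $\deg\Delta\le(s_1-As_0)N$. For large $N$ this forces $As_0\le s_1\le dM(a)$, and so
\begin{equation}\label{eq:s0}
s_0<M(b).
\end{equation}

Let $\calG\subset K\otimes Y_{k-a}$ be the common kernel of the forms in $\calS_0$. Both $\calU$ and $\calG$ are $\sigma$-stable. By Lemma~\ref{lem:stable}, $\calU=K\otimes U$ and $\calG=K\otimes G$, where $U\subset W\otimes Y_a$ and $G\subset Y_{k-a}$ are stable under all partial derivatives. We claim that
\begin{equation}\label{eq:G}
Y_{a+1}\subset G.
\end{equation}
If not, some linear form $g\mapsto(\Theta g)|_{y=0}$ vanishes on $G$, where $\Theta$ is a polynomial in the $\partial_{j,r}$ with a nonzero term of weight at most $a+1$. For any nonzero polynomial $\Theta'$ of weight at most $b$, the form attached to $\Theta\Theta'$ also vanishes on $G$. It is nonzero on $Y_{k-a}$, because $\Theta\Theta'$ has a nonzero term of weight at most $a+b+1=k-a$. So the codimension $s_0$ of $G$ is at least $M(b)$, against \eqref{eq:s0}.

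For $(\uu,r)\in\calS$ and $g\in\calG$, the value $r(g)$ depends only on $\uu$ and $g$. This defines a $K$-linear map $\varphi\colon K\otimes U\otimes G\to\Kh$ with
\begin{equation}\label{eq:phi}
\varphi(\uu\otimes g)\equiv\widehat Z(\uu g)\pmod K,\qquad\sigma\bigl(\varphi(\omega)\bigr)=\rho\,\varphi(\sigma\omega),
\end{equation}
where the second equation expresses that $\calS$ is $\Phi$-stable. Consider any nonzero solution of the second equation. Let $e$ be the largest degree of its values on $U\otimes G$, and let $\psi\ne0$ be the linear form on $U\otimes G$ that gives the coefficient of $x^e$.

In the hypergeometric case, the coefficients of $x^e$ give $\psi=z\psi$, which is impossible. So $\varphi=0$.

In the Euler case, let $\partial=\partial_{1,1}$ act on $U\otimes G$ by the Leibniz rule. Then $\sigma\omega=\omega+x^{-1}\partial\omega+O(x^{-2})$, and the coefficients of $x^{e-1}$ give $e\psi=\psi\circ\partial$. Since $\partial$ is nilpotent, $e=0$ and $\psi\circ\partial=0$. Thus every nonzero solution has degree zero, while $\varphi\circ\partial$ is a solution of negative degree. So $\varphi\circ\partial=0$.

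Finally, let $\uu\in U$, and let $\lambda\in W$ be its constant term. Taylor's formula, with $\gamma$ running over the multi-indices of weight at most $a$, gives
\[
\lambda\otimes1=\sum_\gamma\partial^\gamma\uu\cdot\frac{(-y)^\gamma}{\gamma!}.
\]
By \eqref{eq:G}, the element $\lambda\otimes1$ lies in the image of the multiplication map on $U\otimes G$. In the Euler case so does $\lambda\otimes y_{1,1}$, and hence $\lambda\otimes1$ lies in the image of $\partial(U\otimes G)$. In both cases \eqref{eq:phi} gives $Z(\lambda\otimes1)\in K$, that is, $\lambda\in W_0$. Since $U$ is stable under derivatives, the same holds for every coefficient of $\uu$. So $U\subset W_0\otimes Y_a$, and the lemma follows because $\ff\in K\otimes U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\vartheta_1,\dots,\vartheta_d$ be a basis of $V_k$, and let $\lambda_1,\dots,\lambda_d$ be the dual basis of $W$, which we declare orthonormal in $W\otimes\R$. The vector $\vartheta=\sum\vartheta_i\lambda_i$ represents the inclusion of $V_k$ in $\R$. Since $W_0\ne W$, some nonzero element of $V_k$ is killed by $W_0$. Hence $\vartheta\notin W_0\otimes\R$.

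Let $N\to\infty$, and put
\[
A=\left\lfloor\frac{dM(a)}{M(b)}\right\rfloor+1,\qquad L=AN,\qquad\ell=N+L,\qquad m=NM(a),\qquad Q=\left\lfloor\frac m{2C_1}\right\rfloor.
\]
Consider the matrix
\[
\Omega=\bigl(D_\ell\,\lambda_i(S(fg))\bigr).
\]
Its rows are indexed by the basic $g\in R_{k-a}$ of degree less than $L$. Its $dm$ columns are indexed by the pairs $(i,f)$, with $f\in R_a$ basic of degree less than $N$. Thus $\Omega$ is a linear map on $W\otimes F_N$.

By Newton's interpolation formula, $fg$ is an integer combination of basic elements of degree at most $\ell$, with coefficients of size at most $8^\ell$. So $\Omega$ has integer entries, by Lemma~\ref{lem:height}. Also $\Omega(\vartheta\otimes f)=(D_\ell S(fg))_g$ for $f\in F_N$. Lemmas~\ref{lem:height} and~\ref{lem:small} therefore give, for large $N$,
\begin{equation}\label{eq:norms}
\|\Omega\|\le e^{C\tau\ell},\qquad\|\Omega(\vartheta\otimes f)\|\le e^{C\tau\ell-Q}\|f\|\quad(f\in\calT),
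\end{equation}
where $\dim\calT\ge m/2$.

The kernel of $\Omega$ is defined over $\Q$, so by Lemma~\ref{lem:kernel} it lies in $W_0\otimes F_N$. Since $\vartheta\notin W_0\otimes\R$, the distance from $\vartheta\otimes f$ to the kernel is at least a fixed positive multiple of $\|f\|$. Projecting $\vartheta\otimes\calT$ to the orthogonal complement of the kernel, we obtain a subspace of dimension at least $m/2$ on which $\Omega$ has norm $\ll e^{C\tau\ell-Q}$. So at least $m/2$ of the nonzero singular values of $\Omega$ satisfy this bound.

There are at most $dm$ nonzero singular values, and each is at most $e^{C\tau\ell}$ by \eqref{eq:norms}. The product of their squares is, up to sign, a nonzero coefficient of the characteristic polynomial of $\Omega^{\mathsf T}\Omega$, so it is at least $1$. Taking logarithms, we get
\[
\tfrac12mQ\le C\,dm\,\tau\ell+O(m).
\]
Divide by $mN$ and let $N\to\infty$. Since $\ell=(A+1)N$, the result is
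\[
M(a)\le C\tau d\bra{2+\frac{dM(a)}{M(b)}}.
\]
Hence $M(a)\le4C\tau d$ or $M(b)\le2C\tau d^2$, which is the lower bound in \eqref{eq:main}.
\end{proof}

\section*{Use of AI tools}
The results and the text of this paper were produced by Claude, a language model made by Anthropic. No step of the proofs depends on a computer calculation.

\end{document}
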